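\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cc}{\operatorname{c}}
\newcommand{\e}{\operatorname{e}}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corol}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Cotangent sums and Kloosterman fractions]{On cotangent sums and Kloosterman fractions in short intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The moments and the limit law of the cotangent sum $\cc_0(a/q)$, found by Maier and Rassias and by Bettin, are known when $a$ runs over an interval of length $q^{1/2+\eps}$, the range of Weil's bound. We show that this length can be replaced by an area. If $I,J\subseteq[1,Q]$ are any intervals of length at least $Q^\eps$ with $|I||J|\geq Q^{1/2+\eps}$, then the same results hold on $I$ for almost all $q\in J$. The main step is a power saving for the Duke--Friedlander--Iwaniec bilinear form $\sum\alpha_m\beta_n\e(h\overline m/n)$, with arbitrary coefficients, on every such rectangle. Without coefficients we reach every square of side $Q^{3/13+\eps}$.
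\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the behaviour in short intervals of
\[
\cc_0(a/q):=-\sum_{m=1}^{q-1}\frac mq\cot\Big(\frac{\pi ma}{q}\Big),\qquad (a,q)=1,
\]
a sum that arises from the Nyman--Beurling approach to the Riemann hypothesis (see~\cite{BC}). Maier and Rassias~\cite{MR} found the moments and the limit law of $\cc_0(a/q)/q$ when $a/q$ lies in a fixed subinterval of $(\frac12,1)$. Bettin~\cite[Theorems~1 and~2]{Bet} proved that
\begin{equation}\label{bet}
\frac1{\varphi(q)}\sum_{\substack{1\leq a\leq q\\(a,q)=1}}\Big(\frac{\cc_0(a/q)}q\Big)^k=H_k+O_{k,\eps}(q^{-1+\eps}),\qquad H_k\ll C^kk!,
\end{equation}
with $C$ absolute. Here the $H_k$ are the moments of the distribution function $F$ of $2\pi^{-2}\sum_{n\geq1}d(n)\sin(2\pi nx)/n$, for $x$ uniform in $[0,1]$.

Bettin also pointed out that his method applies when $a$ runs over any interval of length $q^{1/2+\eps}$. This limit has a clear source. The value of $\cc_0(a/q)/q$ is governed by the position of $\overline a/q$ modulo $1$, where $a\overline a\equiv1\pmod q$, and Weil's bound says nothing about Kloosterman sums of length less than $q^{1/2}$. Shorter sums have been estimated for initial intervals~\cite{Kor,BG}, on average over the interval~\cite{BH}, and for moduli that factor well~\cite{HB1}. None of this applies to a given interval in general position and a typical modulus.

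We show that an average over very few consecutive moduli is enough to pass this limit. Throughout the paper $I,J\subseteq[1,Q]$ are sets of consecutive integers, and
\[
X:=|I|,\qquad Y:=|J|,\qquad M:=\max I,\qquad N:=\max J .
\]

\begin{theorem}\label{tcot}
For every $\eps>0$ there is $\delta>0$ with the following property. Suppose that
\begin{equation}\label{area}
X,Y\geq Q^\eps,\qquad XY\geq Q^{1/2+\eps},
\end{equation}
and let $\mathcal A$ be any subset of $I$. Then for all but $O_\eps(YQ^{-\delta})$ moduli $q\in J$, and for all $k\geq0$,
\[
\sum_{\substack{a\in\mathcal A\\(a,q)=1}}\Big(\Big(\frac{\cc_0(a/q)}q\Big)^k-H_k\Big)\ll_{\eps,k}XQ^{-\delta}.
\]
\end{theorem}

\begin{corol}\label{cdist}
Assume~\eqref{area} and let $f$ be bounded and continuous. As $Q\to\infty$, for all but $O_\eps(YQ^{-\delta})$ moduli $q\in J$, the mean of $f(\cc_0(a/q)/q)$ over the $a\in I$ coprime to $q$ is $\int_\R f\,dF+o(1)$.
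\end{corol}

Thus, for $0<\theta\leq\frac12$, the law holds on any given interval of length $Q^{1/2-\theta+\eps}$ for almost all of any $Q^\theta$ consecutive moduli.

Theorem~\ref{tcot} follows from an estimate for bilinear forms with Kloosterman fractions, which is our main result. To state it in full, define a norm on $\R^2$ and two numbers by
\[
|(u,v)|_*:=\max\Big(\frac{|u|}X,\frac{|v|}Y,\frac{|Mv-Nu|}{XY}\Big),
\]
\[
T:=\max\Big(\frac MX,\frac NY\Big),\qquad \lambda:=\max\Big(1,\max_{0\neq w\in\Z^2}\frac1{|w|_*}\Big).
\]
The number $\lambda$ is large when $I\times J$ lies near a rational line of small height through the origin. We always have
\begin{equation}\label{cond}
T\lambda\leq Q .
\end{equation}
This is clear if $\lambda=1$. Otherwise let the maximum be attained at $(u,v)$. If $u\neq0$ then $\lambda M/X\leq M$, and if $u=0$ then $\lambda M/X\leq Y$. The same argument bounds $\lambda N/Y$.

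\begin{theorem}\label{tbil}
For every $\eps>0$ there is $\delta>0$ with the following property. Suppose that~\eqref{area} holds or, more generally, that
\begin{equation}\label{gen}
X,Y\geq Q^\eps,\qquad XY\geq Q^\eps(T\lambda)^{1/2}.
\end{equation}
Then for all complex $|\alpha_m|,|\beta_n|\leq1$ and all integers $1\leq|h|\leq Q^{1/\eps}$,
\begin{equation}\label{bil}
\mathcal B:=\sum_{\substack{m\in I,\ n\in J\\(m,n)=1}}\alpha_m\beta_n\e\Big(\frac{h\overline m}n\Big)\ll_\eps XYQ^{-\delta}.
\end{equation}
\end{theorem}

For $X\asymp Y\asymp Q$, the first power saving in $\mathcal B$ is due to Duke, Friedlander and Iwaniec~\cite{DFI}. It was improved by Bettin and Chandee~\cite{BCh}, by Dong, Robles and Zeindler~\cite{DRZ} and by Pascadi~\cite{Pas}. For fixed $h$, Pascadi's bound gives $\mathcal B\ll(XY)^{1/2}Q^{11/12+o(1)}$, which is non-trivial when $XY\geq Q^{11/6+\eps}$. Wright~\cite{Wri} has adapted the argument of~\cite{BCh} to subdyadic intervals. The method behind these results ends by completing a sum over one variable to a modulus divisible by another. For $I,J\subseteq[Q/2,Q]$, that step needs an interval longer than $Q^{1/2}$. Theorem~\ref{tbil} applies to every square of side $Q^{1/4+\eps}$.

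\begin{remark}
If $X=Y$ and $\lambda=1$, then~\eqref{gen} holds as soon as $X\geq Q^{1/5+\eps}$. For instance, Roth's theorem gives $\lambda=1$ for large $Q$ if $X\leq Q^{1/4}$, $N\asymp Q$ and $M=\lfloor\vartheta N\rfloor$, where $\vartheta$ is a fixed algebraic irrational.
\end{remark}

When there are no coefficients we can go below the exponent $\frac14$ for every square.

\begin{theorem}\label{tsq}
For every $\eps>0$ there is $\delta>0$ such that, if $X=Y\geq Q^{3/13+\eps}$, then for all integers $h\neq0$ and $k\geq0$,
\[
\sum_{\substack{a\in I,\ q\in J\\(a,q)=1}}\e\Big(\frac{h\overline a}q\Big)\ll_\eps\frac{|h|X^2}{Q^{\delta}},\qquad
\sum_{\substack{a\in I,\ q\in J\\(a,q)=1}}\Big(\Big(\frac{\cc_0(a/q)}q\Big)^k-H_k\Big)\ll_{\eps,k}\frac{X^2}{Q^{\delta}}.
\]
\end{theorem}

The first bound is a local form of the theorem of Dinaburg and Sinai~\cite{DS} that the least solution of $ax-qy=1$ is equidistributed. Weil's bound would require $X\geq Q^{1/2+\eps}$.

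The proofs rest on the following observation. The fraction $\overline m/n$ has modulus $n$ on a horizontal line and, by reciprocity, modulus $m$ on a vertical one. On a lattice line of direction $(u,v)$ it has modulus $mv-nu$. If this number has only small prime factors, there is cancellation on very short segments of the line. The next result says that such lines cover the rectangle evenly.

\begin{prop}\label{pcov}
Let $0<\eta\leq\frac1{100}$, $r:=\lceil40/\eta\rceil$ and $W:=Q^\eta$. Suppose that
\begin{equation}\label{hyp}
X,Y\geq W^2,\qquad T\geq W,\qquad (XY)^2\geq W^4T\lambda .
\end{equation}
Put $U:=X/W$, $V:=Y/W$, $K:=\max(MV,NU)$, $L:=K^{1/r}$ and
\begin{align*}
\cW&:=\{(u,v)\in\Z^2:\ \gcd(u,v)=1,\ \tfrac12\leq\max(|u|/U,|v|/V)\leq1\},\\
\gamma(\Delta)&:=\#\{(n_1,\dots,n_r)\in\Z^r:\ L/2<n_i\leq L,\ n_1\cdots n_r=\Delta\}.
\end{align*}
Then there are $\sigma\gg_\eta1$ and $\delta=\delta(\eta)>0$ such that
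\[
\sum_{\substack{m\in I,\ n\in J\\(m,n)=1}}\Big|\sigma-\frac1{UV}\sum_{(u,v)\in\cW}\gamma(mv-nu)\Big|\ll_\eta XYQ^{-\delta}.
\]
\end{prop}

Several ingredients are borrowed. The cancellation for smooth moduli is the $q$-analogue of van der Corput's method, due to Heath-Brown and to Graham and Ringrose (see~\cite{GR,HB1}). Changing the modulus by reciprocity is central to~\cite{DFI}. Replacing $1$ by a flexible weight that is constant in mean is in the spirit of Jutila's circle method~\cite{Jut}. Our use of Dirichlet polynomials follows the work on smooth numbers in short intervals~\cite{Bal,HB2}, and Lemma~\ref{lmean} takes the place of Heath-Brown's sparse mean value theorem from~\cite{HB2}.

\begin{remark}
We prove nothing for a single prescribed prime modulus. Also, $\delta$ is effective but very small, so Theorem~\ref{tbil} does not improve the known exponents for dyadic ranges.
\end{remark}

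We write $\e(x):=e^{2\pi ix}$, $\|x\|$ for the distance from $x$ to $\Z$, and $\E$ for an average over a finite set. We always assume that $Q$ is large.

\section{Proof of Proposition~\ref{pcov}}

In this section implied constants may depend on $\eta$. Put $Z:=XY/W=XV=YU$. Then
\[
K=TZ,\qquad W^3\leq Z\leq K\leq Q^2,\qquad U,V\geq W,\qquad W^{3/r}\leq L\leq W^{1/20}.
\]
For $w=(u,v)\in\cW$ let $\Delta_w:=Mv-Nu$. Then $|\Delta_w|\leq2K$ and
\begin{equation}\label{range}
|mv-nu-\Delta_w|\leq2Z\qquad(m\in I,\ n\in J).
\end{equation}
We shall split $\gamma$ into a model $\gamma^\sharp$, which produces $\sigma$, and a remainder $\gamma^\flat$, which we treat by the circle method. We begin with a standard estimate. Let
\[
S_0(t):=\int_{L/2}^Ly^{-it}\,dy\ll\frac L{1+|t|}.
\]

\begin{lemma}\label{lzeta}
There is $\kappa=\kappa(r)\in(0,\frac12]$ such that, for $d\leq L^{1/4}$, $x\in\Z$ and $|t|\leq K$,
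\[
\sum_{\substack{L/2<n\leq L\\ n\equiv x\ (\mathrm{mod}\ d)}}n^{-it}=\frac{S_0(t)}d+O(L^{1-\kappa}).
\]
\end{lemma}

\begin{proof}
Comparing the sum with the integral gives an error $O(1+|t|)$, which suffices for $|t|\leq L^{1/2}$. For larger $|t|$ we have $S_0(t)\ll L^{1/2}$. Put $P:=L/d$ and choose $2\leq l\ll1$ so that $\Lambda:=|t|P^{-l}$ lies in $[P^{-3/2},P^{-1/2}]$. The $l$-th derivative of $j\mapsto t\log(dj+x)$ has order $\Lambda$. By van der Corput's estimates~\cite[Theorems 5.9, 5.11, 5.13]{Tit}, the sum is
\[
\ll P\Lambda^{1/(2^l-2)}+P^{1-4/2^l}\Lambda^{-1/(2^l-2)}.
\]
Both terms save a power of $P$, since $\frac32/(2^l-2)<4/2^l$.
\end{proof}

Set $D:=L^{\kappa/(2r+10)}$. This is at least a fixed power of $Q$. Let $\Phi$ be the multiplicative convolution of $r$ copies of $\mathbf 1_{[1/2,1]}$. It is Lipschitz and supported in $[2^{-r},1]$, and for continuous $f$ it satisfies
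\begin{equation}\label{phi}
\int_{[L/2,L]^r}f(y_1\cdots y_r)\,dy_1\cdots dy_r=\int f(y)\Phi(y/K)\,dy .
\end{equation}
For $(b,d)=1$ let
\begin{equation}\label{gd}
g(d):=\frac1{d^{r}}\sum_{x_1,\dots,x_r\ (\mathrm{mod}\ d)}\e\Big(\frac{bx_1\cdots x_r}d\Big).
\end{equation}
Summing over $x_1$ shows that $g(d)$ is the probability that $d\mid x_2\cdots x_r$. Hence $g$ is independent of $b$ and multiplicative, and $0\leq g(d)\leq\min(1,\tau_r(d)/d)$, where $\tau_r$ is the $r$-fold divisor function. Writing $R_d$ for the Ramanujan sum, define
\[
\gamma^\sharp(\Delta):=\Phi(\Delta/K)\sum_{d\leq D}g(d)R_d(\Delta),\qquad\gamma^\flat:=\gamma-\gamma^\sharp .
\]
These functions and $\gamma$ are supported in $[2^{-r}K,K]$. All three are $\ll Q^{o(1)}$, by the divisor bound and $|R_d(\Delta)|\leq(d,\Delta)$.

\begin{lemma}\label{lsharp}
There is $\sigma\gg1$ such that, for all coprime $m\in I$ and $n\in J$,
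\[
\sum_{(u,v)\in\cW}\gamma^\sharp(mv-nu)=\sigma UV+O(UV/D).
\]
\end{lemma}

\begin{proof}
By~\eqref{range} we may replace $\Phi((mv-nu)/K)$ by $\Phi(\Delta_w/K)$, with total error $O(Q^{o(1)}UV/T)$. Let $\Omega(y,z):=\Phi((MVz-NUy)/K)$ if $\frac12\leq\max(|y|,|z|)\leq1$, and let $\Omega(y,z):=0$ otherwise. If $K=MV$, then for each $y\in[-1,-\frac12]$ the argument of $\Phi$ covers $[0,1]$ as $z$ runs over $[-1,1]$. Hence $\iint\Omega\gg1$. The case $K=NU$ is symmetric.

Let $j\leq\max(U,V)$, and split the $(u,v)\in j\Z^2$ into classes modulo $jd$. Since $(m,n)=1$, the mean of $R_d(mv-nu)$ over these classes is $\varphi(d)\mathbf 1_{d\mid j}$. Therefore
\[
\sum_{(u,v)\in j\Z^2}\Omega\Big(\frac uU,\frac vV\Big)R_d(mv-nu)=\mathbf 1_{d\mid j}\frac{\varphi(d)UV}{j^2}\iint\Omega+O\Big(\frac{d^3(U+V)}j\Big).
\]
We multiply by $\mu(j)g(d)$ and sum over $j$ and $d$. This gives $\sigma UV+O(D^4(U+V)\log Q)$, where
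\[
\sigma:=\frac6{\pi^2}\Big(\iint\Omega\Big)\sum_{d\leq D}\frac{\mu(d)g(d)}{\prod_{p\mid d}(p+1)} .
\]
The last sum tends to $\prod_p(1-g(p)/(p+1))>0$. The errors are acceptable because $T,U,V\geq W\geq D^{20}$.
\end{proof}

The last condition in~\eqref{hyp} is used only in the next lemma. Let $\cW'$ be the set of $w\in\cW$ with $\Delta_w\geq2^{-r-1}K$, and put $T_1:=TD^2\leq K$. We shall use the inequality
\begin{equation}\label{fejer}
\int_{-T_1}^{T_1}\Big|\sum_jb_jy_j^{it}\Big|^2dt\ll T_1\sum_{|\log(y_j/y_l)|\leq1/T_1}|b_jb_l| .
\end{equation}
It holds for all positive reals $y_j$, as one sees by majorizing $\mathbf 1_{[-T_1,T_1]}$ by a Fej\'er kernel.

\begin{lemma}\label{lmean}
Let $|\tau|\leq3Z$ and $Z/W\leq A\leq K$. Let
\[
\cM(t)=\sum_{w\in\cW'}b_w(\Delta_w+\tau)^{it},\qquad\mathcal P(t)=\sum_{2^{-r}A\leq a\leq A}b'_aa^{-it},
\]
with $b_w,b'_a\ll Q^{o(1)}$. Then $\int_{-T_1}^{T_1}|\cM(t)\mathcal P(t)|^2\,dt\ll Q^{o(1)}(DUVA)^2$.
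\end{lemma}

\begin{proof}
We apply~\eqref{fejer} to $\cM\overline{\mathcal P}$. A quadruple $(w,a,w',a')$ contributes only if $a\Delta_w-a'\Delta_{w'}\ll AZ$. In that case
\[
z:=aw-a'w'\quad\text{satisfies}\quad|z|_*\ll A/W .
\]
It is enough to show that there are $\ll Q^{o(1)}(UVA)^2/T$ such quadruples.

Suppose first that $z$ is a multiple of $w$, possibly zero. Then $w'=w$, because both vectors are primitive and $\Delta_w,\Delta_{w'}>0$. Hence $a-a'\ll A/T$. This case gives $O(UV(A+A^2/T))$ quadruples.

Now fix $w$, and fix $z$ that is not a multiple of $w$. Then $a'$ divides the non-zero integer $\det(w,z)$, so it has $Q^{o(1)}$ possible values. As $w$ is primitive, the congruence $aw\equiv z\pmod{a'}$ determines $a$ modulo $a'$. This leaves $O(1)$ values of $a$, and then $w'$ is determined.

It remains to count the vectors $z$. The ball $|z|_*\leq R$ has area $O(R^2XY/T)$. If its lattice points are collinear, at most $2R\lambda$ of them are non-zero. If they are not, their number is bounded by a constant times the area, by Pick's formula. Taking $R\asymp A/W$, we find that the total number of quadruples is
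\[
\ll Q^{o(1)}UV\Big(A\lambda+\frac{A^2UV}T\Big).
\]
The second term dominates, since $AUV\geq(XY)^2/W^4\geq T\lambda$.
\end{proof}

Fix a smooth $\chi:\R\to[0,1]$ that equals $1$ on $[-2,2]$ and is supported in $[-3,3]$. Put
\[
\Gamma_w(\xi):=\sum_{\Delta\in\Z}\gamma^\flat(\Delta)\chi\Big(\frac{\Delta-\Delta_w}Z\Big)\e(\Delta\xi).
\]
Let $\mathfrak M$ be the set of $\xi\in\R/\Z$ with $\|d\xi\|\leq D/Z$ for some $1\leq d\leq D$, and let $\mathfrak m$ be its complement.

\begin{lemma}\label{lmajor}
For $\xi\in\mathfrak M$ we have $\sum_{w\in\cW}|\Gamma_w(\xi)|\ll UVZD^{-3}$.
\end{lemma}

\begin{proof}
Only $w\in\cW'$ contribute. Write $\xi=b/d+\beta$ with $(b,d)=1$, $d\leq D$ and $|\beta|\leq D/Z$. Let
\[
\chi_w(y):=\chi\Big(\frac{y-\Delta_w}Z\Big)\e(\beta y),\qquad\widetilde\chi_w(t):=\int_0^\infty\chi_w(y)y^{it-1}\,dy .
\]
The function $\Phi(y/K)\chi_w(y)$ has total variation $O(D)$, and distinct fractions with denominators at most $D$ are at least $D^{-2}$ apart. Opening the Ramanujan sums and summing by parts, we get
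\[
\sum_\Delta\gamma^\sharp(\Delta)\chi_w(\Delta)\e(b\Delta/d)=g(d)\int\chi_w(y)\Phi(y/K)\,dy+O(D^5).
\]
In the corresponding sum with $\gamma$ we split $n_1,\dots,n_r$ into classes $x_1,\dots,x_r$ modulo $d$. Let $S_i(t)$ be the sum in Lemma~\ref{lzeta} with $x=x_i$. Mellin inversion, \eqref{phi} and~\eqref{gd} give
\[
\Gamma_w(\xi)=\sum_{x_1,\dots,x_r}\e\Big(\frac{bx_1\cdots x_r}d\Big)\frac1{2\pi}\int_\R\widetilde\chi_w(t)\Big(S_1\cdots S_r-\frac{S_0^r}{d^r}\Big)(t)\,dt+O(D^5).
\]
Integration by parts shows that $\widetilde\chi_w(t)\ll_jT^{-1}(TD/|t|)^j$ for every $j$. So the range $|t|>T_1$ contributes $O(1)$.

We now sum over $w$ with unimodular coefficients chosen to produce $\sum|\Gamma_w(\xi)|$, and substitute $y=\Delta_w+\tau$ in $\widetilde\chi_w$. We obtain
\begin{equation}\label{red}
\sum_{w\in\cW}|\Gamma_w(\xi)|\ll\frac{D^rZ}K\sup\int_{-T_1}^{T_1}|\cM|\,\Big|S_1\cdots S_r-\frac{S_0^r}{d^r}\Big|\,dt+UVD^5 .
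\end{equation}
The supremum is over the $x_i$ and over the $\cM$ of Lemma~\ref{lmean} with $b_w\ll1$.

By Lemma~\ref{lzeta} and $\cM\ll UV$, the range $|t|\leq L^{\kappa/2}$ contributes $O(UVKL^{-\kappa/2})$ to the integral. The term $S_0^r/d^r$ contributes no more than this in the remaining range. In that range Lemma~\ref{lzeta} also gives $S_1\ll L^{1-\kappa/2}$.

Choose $j$ so that $B:=L^j$ lies in $[T_1,T_1L)$, and put $A:=L^{r-1-j}$. Then $A>Z/(LD)^2\geq Z/W$, and so $1\leq j\leq r-2$. By~\eqref{fejer} and Lemma~\ref{lmean},
\[
\int_{-T_1}^{T_1}|S_2\cdots S_{j+1}|^2\ll Q^{o(1)}B^2,\qquad\int_{-T_1}^{T_1}|\cM S_{j+2}\cdots S_r|^2\ll Q^{o(1)}(DUVA)^2 .
\]
Since $LAB=K$, the Cauchy--Schwarz inequality shows that the integral in~\eqref{red} is $\ll Q^{o(1)}DUVKL^{-\kappa/2}$. The lemma follows from $L^{\kappa/2}=D^{r+5}$ and $D^8\leq Z$.
\end{proof}

On the minor arcs we need no arithmetic information about $\gamma$. The saving comes from the number of different directions.

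\begin{lemma}\label{lminor}
Let $f$ be supported in $I\times J$ with $|f|\leq1$, and let $\widehat f(\zeta_1,\zeta_2):=\sum f(m,n)\e(m\zeta_1+n\zeta_2)$. Then
\[
\sum_{(u,v)\in\cW}\int_{\mathfrak m}|\widehat f(\xi v,-\xi u)|^2\,d\xi\ll\frac{(XY)^2UV}{ZD^{1/4}} .
\]
\end{lemma}

\begin{proof}
We first note that, for $(u,v)\in\cW$ and $s<W/2$,
\begin{equation}\label{star}
\|\xi v\|\leq s/X\ \text{ and }\ \|\xi u\|\leq s/Y\quad\Longrightarrow\quad\|\xi\|\leq2s/Z .
\end{equation}
Indeed, let $z_1,z_2$ be the integers nearest to $\xi v,\xi u$. Then $|uz_1-vz_2|\leq2s/W<1$, so $(z_1,z_2)=j(v,u)$ with $j\in\Z$. Since $|v|\geq V/2$ or $|u|\geq U/2$, we get $|\xi-j|\leq2s/Z$.

Let $\mathcal R$ be the box $|\zeta_1|\leq\frac1{4X}$, $|\zeta_2|\leq\frac1{4Y}$. The function
\[
\Psi(m,n):=XY\iint_{\mathcal R}\e\big((M-m)\zeta_1+(N-n)\zeta_2\big)\,d\zeta
\]
is real and at least $\pi^{-2}$ on $I\times J$. Write $f=f_1\Psi$, with $f_1\ll1$ supported in $I\times J$. By the Cauchy--Schwarz inequality, $|\widehat f(\zeta)|^2\leq XY\iint_{\zeta+\mathcal R}|\widehat f_1|^2$. Parseval's identity then bounds the sum in the lemma by
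\[
\ll(XY)^2\sup_\zeta\sum_{w\in\cW}\operatorname{meas}\mathfrak m_w(\zeta),
\]
where
\[
\mathfrak m_w(\zeta):=\{\xi\in\mathfrak m:\ \|\xi v-\zeta_1\|\leq1/X,\ \|\xi u+\zeta_2\|\leq1/Y\}.
\]
Applying~\eqref{star} to differences shows that each $\mathfrak m_w(\zeta)$ has measure $O(1/Z)$. Put $\rho:=D^{-1/4}$. It suffices to prove that fewer than $12\rho UV$ of these sets are non-empty.

Suppose otherwise. If $\mathfrak m_w(\zeta)\neq\emptyset$, then $\|u\zeta_1+v\zeta_2\|\leq2/W$. Some value of $v$ occurs for at least $4\rho U$ of these $w$. Taking differences, we find at least $4\rho U$ integers $u\in[0,2U]$ with $\|u\zeta_1\|\leq s:=4/W$. Two of them differ by some $1\leq d_1\leq1/\rho$, and then $\nu:=\|d_1\zeta_1\|\leq2s$.

Assume that $\nu>0$. As $u$ runs through a class modulo $d_1$ in $[0,2U]$, the point $u\zeta_1$ moves around $\R/\Z$ in steps of length $\nu$. It makes at most $2U\nu/d_1+2$ visits to $[-s,s]$, each of at most $4s/\nu$ steps. Hence
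\[
4\rho U\leq8sU+8d_1s/\nu .
\]
Since $s=o(\rho)$, we conclude that $\|d_1\zeta_1\|\ll\rho^{-2}/X$. This also holds if $\nu=0$. In the same way, $\|d_2\zeta_2\|\ll\rho^{-2}/Y$ for some $1\leq d_2\leq1/\rho$.

Let $d:=d_1d_2\leq D$, and take $\xi$ in any non-empty $\mathfrak m_w(\zeta)$. Then $\|d\xi v\|\ll\rho^{-3}/X$ and $\|d\xi u\|\ll\rho^{-3}/Y$. By~\eqref{star}, $\|d\xi\|\ll D^{3/4}/Z$. This contradicts $\xi\in\mathfrak m$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pcov}]
For $(m,n)\in I\times J$, let $f(m,n)$ be the sign of $\sum_{\cW}\gamma^\flat(mv-nu)$. By~\eqref{range},
\[
\sum_{m\in I,\ n\in J}\Big|\sum_{(u,v)\in\cW}\gamma^\flat(mv-nu)\Big|=\sum_{w=(u,v)\in\cW}\int_0^1\widehat f(\xi v,-\xi u)\Gamma_w(-\xi)\,d\xi .
\]
The set $\mathfrak M$ has measure $O(D^2/Z)$ and $|\widehat f|\leq XY$. So, by Lemma~\ref{lmajor}, it contributes $O(XYUV/D)$. For each $w$ we have $\int_0^1|\Gamma_w|^2\ll Q^{o(1)}Z$. By the Cauchy--Schwarz inequality and Lemma~\ref{lminor}, the set $\mathfrak m$ contributes $\ll Q^{o(1)}XYUVD^{-1/8}$. Together with Lemma~\ref{lsharp}, this proves the proposition.
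\end{proof}

\section{Proof of Theorem~\ref{tbil}}

The first lemma is the reciprocity law along an arbitrary lattice line.

\begin{lemma}\label{lline}
Let $m,n,u,v\in\Z$ with $\gcd(u,v)=1$ and $\Delta:=mv-nu\neq0$. There is $t_0\in\Z$ such that $\gcd(m+tu,n+tv)=\gcd(t+t_0,\Delta)$ for all $t\in\Z$. When this number is $1$ and $n+tv\geq1$, we have
\[
\frac{\overline{m+tu}}{n+tv}\equiv-\frac{\overline{t+t_0}}\Delta+\frac v{\Delta(n+tv)}\pmod1 .
\]
\end{lemma}

\begin{proof}
Choose $u',v'$ with $uv'-vu'=1$. Then $(m,n)=t_0(u,v)-\Delta(u',v')$ for some $t_0\in\Z$. With $x:=t+t_0$ we get
\[
m_t:=m+tu=xu-\Delta u',\qquad n_t:=n+tv=xv-\Delta v',
\]
which gives the first claim. If $x\overline x-\Delta y=1$, put $m^*:=u'\overline x-uy$ and $n^*:=v'\overline x-vy$. Direct computation gives $m_tn^*-n_tm^*=1$ and $\Delta n^*+\overline xn_t=v$. The first identity says that $n^*$ is the inverse of $m_t$ modulo $n_t$. Dividing the second by $\Delta n_t$ proves the congruence.
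\end{proof}

The second lemma is a form of the $q$-van der Corput method. We use Weil's theorem in the following form (see~\cite{Bom}). If a rational function $R$ over $\mathbb F_p$ has a simple pole, then $\sum_y\e(R(y)/p)\ll p^{1/2}$, where the poles are omitted and the constant depends only on the degree of $R$.

\begin{lemma}\label{lvdc}
Let $j\geq1$ and $q_0,q_1,\dots,q_j\leq P$, where $q_0$ is squarefree and coprime to $bq_1\cdots q_j$. Let $\phi_0(t):=\e(b\overline t/q_0)$ if $(t,q_0)=1$, and $\phi_0(t):=0$ otherwise. For $1\leq i\leq j$, let $\phi_i$ have period $q_i$ and satisfy $|\phi_i|\leq1$. Let $\pi_0$ be a real polynomial of degree less than $j$. Then, for all integers $t_0$ and $S\geq1$,
\[
\E_{1\leq t\leq S}\ \phi_0(t+t_0)\phi_1(t)\cdots\phi_j(t)\e(\pi_0(t))\ll_jq_0^{-1/(3\cdot2^j)}+P^2/S .
\]
\end{lemma}

\begin{proof}
Replace $t$ by $t+q_1z_1+\dots+q_jz_j$ and average over $0\leq z_i<q_0$. The error is $O_j(P^2/S)$. Now fix $t$. The factor $\phi_i$ does not depend on $z_i$, and every monomial in $z_1,\dots,z_j$ coming from $\pi_0$ omits at least one variable. So the average over $z$ has the form
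\[
\E_z\ \phi_0(t+t_0+q_1z_1+\dots+q_jz_j)\,b_1(z)\cdots b_j(z),
\]
where $|b_i|\leq1$ and $b_i$ is independent of $z_i$. We remove the $b_i$ by $j$ applications of the Cauchy--Schwarz inequality. As the $q_i$ are invertible modulo $q_0$, the $2^j$-th power of the absolute value is at most
\[
\E_{y\in\Z/q_0\Z,\ a\in(\Z/q_0\Z)^j}\prod_{\omega\in\{0,1\}^j}\mathcal C^{|\omega|}\phi_0(y+\omega\cdot a),
\]
where $\mathcal C$ is complex conjugation. This average factors over the primes $p\mid q_0$.

For all but a proportion $2^j/p$ of the $a\in\mathbb F_p^j$, we have $\omega\cdot a\neq0$ for every $\omega\neq0$. For such $a$, the function $\sum_\omega(-1)^{|\omega|}/(y+\omega\cdot a)$ has a simple pole at $y=0$. By Weil's theorem each local factor is therefore $O_j(p^{-1/2})$, and their product is $O_j(q_0^{-1/3})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tbil}]
By~\eqref{cond}, it is enough to assume~\eqref{gen}. We may suppose that $\eps\leq\frac1{10}$. Take $\eta:=\eps/10$ and $W:=Q^\eta$. Implied constants may depend on $\eps$. We call a quantity \emph{small} if it is $O(Q^{-\delta})$ for some $\delta=\delta(\eps)>0$.

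\smallskip
\emph{Step 1: subdivision.} Cut each of $I$ and $J$ into $\lfloor W^2\rfloor$ intervals whose lengths differ by at most one. Discard the first $\lceil2W\rceil$ pieces of $J$, which contribute $O(XY/W)$ to $\mathcal B$. Let $I'\times J'$ be a remaining rectangle, and mark its parameters with primes. Then
\[
X',Y'\gg W^8,\qquad\min J'\geq WY',\qquad W\leq T'\ll W^2T .
\]
The inequality $|Mv-Nu|\leq|M'v-N'u|+X|v|+Y|u|$ gives $|w|_*\leq3|w|_*'$, so $\lambda'\leq3\lambda$. Hence
\[
(X'Y')^2\gg W^{-8}(XY)^2\geq W^{12}T\lambda\gg W^{10}T'\lambda' .
\]
We may therefore assume that $I\times J$ itself satisfies~\eqref{hyp} and that $\min J\geq WY$. We keep the notation of the previous section.

\smallskip
\emph{Step 2: inserting the weight.} Extend $\alpha$ and $\beta$ by zero. For $n\geq1$ let $E(m,n):=\e(h\overline m/n)$ if $(m,n)=1$, and let $E(m,n):=0$ otherwise. By Proposition~\ref{pcov}, it suffices to show that
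\begin{equation}\label{weighted}
\frac1{XYUV}\sum_{(u,v)\in\cW}\ \sum_{m\in I,\ n\in J}\gamma(mv-nu)\alpha_m\beta_nE(m,n)
\end{equation}
is small.

Let $\gamma^*(\Delta):=\gamma(\Delta)$ if both $(\Delta,h)$ and the squarefull part of $\Delta$ are at most $L$, and let $\gamma^*(\Delta):=0$ otherwise. If $\gamma(\Delta)\neq0$, all prime factors of $\Delta$ are at most $L$. So if its squarefull part exceeds $L$, then $\Delta$ has a squarefull divisor in $(L,L^3]$. It follows that an interval of length $4Z$ contains $\ll ZL^{-1/2}+Q^{o(1)}Z/L$ integers at which $\gamma\neq\gamma^*$. For given $(u,v)$, each value of $mv-nu$ is taken $O(W)$ times on $I\times J$. By~\eqref{range} and $WZ=XY$, replacing $\gamma$ by $\gamma^*$ in~\eqref{weighted} causes a small error.

\smallskip
\emph{Step 3: removing the coefficients.} Let $S:=\lfloor W^{1/2}\rfloor$ and $1\leq t\leq S$. The shift $(m,n)\mapsto(m+tu,n+tv)$ preserves $mv-nu$, and it moves a proportion $O(S/W)$ of $I\times J$ outside the rectangle. Let $x=(m,u)$ and $y=(n,v)$ run over the integer points of $I\times[-U,U]$ and $J\times[-V,V]$, and put
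\[
\varpi(x,y):=\mathbf 1_{(u,v)\in\cW}\,\gamma^*(mv-nu)\ll Q^{o(1)} .
\]
It is now enough to show that
\[
\Sigma:=\E_{1\leq t\leq S}\,\E_{x,y}\ \alpha_{m+tu}\,\beta_{n+tv}\,\varpi(x,y)E(m+tu,n+tv)
\]
is small. For fixed $t$, the first factor depends only on $x$ and the second only on $y$. H\"older's inequality in $t$ and two applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{box}
|\Sigma|^4\leq\E_{x_1,x_2,y_1,y_2}\prod_{i,l\in\{1,2\}}\varpi(x_i,y_l)\ \Big|\E_{1\leq t\leq S}\,E_{11}(t)\overline{E_{12}(t)}\,\overline{E_{21}(t)}E_{22}(t)\Big|,
\end{equation}
where $E_{il}(t):=E(m_i+tu_i,n_l+tv_l)$. Write $\Delta_{il}:=m_iv_l-n_lu_i$. We consider only quadruples for which the product of the $\varpi$ is non-zero.

\smallskip
\emph{Step 4: common factors.} We use the following remark. Suppose that $1\leq\Delta\leq Q^2$ and $(a,\Delta)\leq G$, and let $z$ run over at least $L$ consecutive integers. Then $(az+b,\Delta)>GL$ for only a proportion $\ll Q^{o(1)}/L$ of the $z$. Indeed, for each divisor $d>GL$ of $\Delta$, the condition $d\mid az+b$ confines $z$ to one class modulo $d/(a,d)>L$.

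By the remark with $a=G=1$, we may discard from~\eqref{box} the quadruples for which one of $\gcd(m_1,u_1)$, $\gcd(n_1,v_1)$, $\gcd(\Delta_{11},u_2)$ exceeds $L$. Since $\gcd(u_1,v_1)=1$, the first two of these numbers equal $\gcd(\Delta_{11},u_1)$ and $\gcd(\Delta_{11},v_1)$. Now $\Delta_{12}$ and $\Delta_{22}$ are linear in $n_2$, with coefficients $-u_1$ and $-u_2$, and $\Delta_{21}$ is linear in $m_2$, with coefficient $v_1$. By the remark with $G=L$, we may also assume that
\[
\gcd(\Delta_{11},\Delta_{il})\leq L^2\qquad\text{for }(i,l)\neq(1,1).
\]
The discarded quadruples contribute $\ll Q^{o(1)}/L$ to~\eqref{box}.

\smallskip
\emph{Step 5: cancellation along the lines.} Fix a remaining quadruple. Consider the primes that divide $\Delta_{11}$ exactly once and do not divide $h\Delta_{12}\Delta_{21}\Delta_{22}$. Their product is at least $\Delta_{11}/L^8\geq2^{-r}L^{r-8}>L$, and each is at most $L$. So some of them have a product $q_0\in(L,L^2]$.

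The numbers $\Delta_{11}/q_0$, $\Delta_{12}$, $\Delta_{21}$, $\Delta_{22}$ are coprime to $q_0$. Each is at most $L^r$ and has no prime power divisor larger than $L$. Grouping the prime powers greedily, we write each as a product of at most $r$ pairwise coprime integers not exceeding $L^2$.

Apply Lemma~\ref{lline} and the Chinese remainder theorem to each $E_{il}$. The function averaged over $t$ in~\eqref{box} takes the form
\[
\phi_0(t+t_0)\phi_1(t)\cdots\phi_j(t)\,\e\Big(\sum_{i,l}\frac{(-1)^{i+l}hv_l}{\Delta_{il}(n_l+tv_l)}\Big),
\]
with $\phi_0,\dots,\phi_j$ as in Lemma~\ref{lvdc} and $P=L^2$. After adding constant factors $\phi_i=1$, we may take $j:=4r+\lceil(1+1/\eps)/\eta\rceil$. Since $n_l\geq WY$, we have $|tv_l/n_l|\leq1/W$. Expanding in a geometric series, we see that the last phase is a real polynomial of degree less than $j$, up to an error $O(|h|W^{-j})=O(1/Q)$.

Lemma~\ref{lvdc} now bounds the average over $t$ by $O(L^{-1/(3\cdot2^j)}+L^4/S+1/Q)$. As $S\gg L^{10}$ and $L$ is at least a fixed power of $Q$, it follows that $\Sigma$ is small.
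\end{proof}

\section{Proof of Theorems~\ref{tcot} and~\ref{tsq}}

For $x=\overline a/q\in[0,1)$ put $G(x):=\cc_0(a/q)/q$. Let $1=v_0\leq v_1<v_2<\cdots$ be the denominators of the convergents of $x$. By~\cite[(1.2), (1.3) and Proposition~1]{Bet}, there is a function $\Theta$, independent of $x$, such that
\begin{equation}\label{cf}
G(x)=\sum_{l\geq1}(-1)^l\Theta(v_{l-1},v_l),\qquad\Theta(v,v')\ll\frac{\log(2v')}{v}.
\end{equation}
The sum is finite. It allows us to pass from the discrepancy of the $\overline a/q$ to the moments of $\cc_0$.

\begin{lemma}\label{lmom}
Let $0<\delta\leq1$. Let $\mathcal X$ be a family of at most $n$ rationals in $[0,1)$ with denominators at most $Q$. Suppose that every interval in $[0,1)$ of length $\ell\geq0$ contains $\ell|\mathcal X|+O(nQ^{-\delta})$ of them. Then
\[
\sum_{x\in\mathcal X}(G(x)^k-H_k)\ll_{k,\delta}nQ^{-\delta/10}.
\]
\end{lemma}

\begin{proof}
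Let $R:=Q^{\delta/4}$. For any real $x\in[0,1)$, let $G_R(x)$ be the part of the sum~\eqref{cf} with $v_l\leq R$. The $v_l$ grow at least geometrically, so $G_R\ll\log Q$ everywhere and $G\ll\log Q$ on $\mathcal X$. The function $G_R$ is constant between consecutive Farey fractions of order $2R$. Hence
\[
\sum_{x\in\mathcal X}G_R(x)^k=|\mathcal X|\int_0^1G_R^k+O(nR^2Q^{-\delta}\log^kQ).
\]
Let $x\in\mathcal X$ with $G(x)\neq G_R(x)$, and let $v$ be the last $v_l$ not exceeding $R$. Then $\|vx\|<1/R$ and $G(x)-G_R(x)\ll(\log Q)/v$. The set of $x$ with $\|vx\|<1/R$ for some $v\leq R^{1/2}$ is a union of $O(R)$ intervals of total length $O(R^{-1/2})$. It therefore contains $O(nR^{-1/2})$ members of $\mathcal X$. For all other members, $G-G_R\ll R^{-1/2}\log Q$. We conclude that
\[
\sum_{x\in\mathcal X}G(x)^k=|\mathcal X|\int_0^1G_R^k+O(nQ^{-\delta/8}\log^kQ).
\]
This formula also applies to the family $\{b/p:1\leq b<p\}$, where $p\in[Q/2,Q]$ is prime. Comparison with~\eqref{bet} gives $\int_0^1G_R^k=H_k+O(Q^{-\delta/10})$, and the lemma follows.
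\end{proof}

\begin{proof}[Proof of Theorem~\ref{tcot} and Corollary~\ref{cdist}]
We may assume that $\eps\leq1$. Apply Theorem~\ref{tbil} with $\alpha=\mathbf 1_{\mathcal A}$ and suitable unimodular $\beta_q$. For some $\delta_0=\delta_0(\eps)\in(0,1]$ we obtain
\[
\sum_{q\in J}\ \sum_{1\leq h\leq Q}\frac1h\Big|\sum_{\substack{a\in\mathcal A\\(a,q)=1}}\e\Big(\frac{h\overline a}q\Big)\Big|\ll XYQ^{-\delta_0}\log Q .
\]
So the sum over $h$ is at most $XQ^{-\delta_0/2}$ for all but $O(YQ^{-\delta_0/3})$ moduli $q$. For these good moduli, the Erd\H os--Tur\'an inequality shows that the fractions $\overline a/q$ satisfy the hypothesis of Lemma~\ref{lmom} with $n=X$ and $\delta=\delta_0/2$. This proves Theorem~\ref{tcot}.

If $\mathcal A=I$, the number of terms is $X\varphi(q)/q+O(d(q))\gg XQ^{-o(1)}$. Thus every moment of $\cc_0(a/q)/q$ tends to the corresponding $H_k$, uniformly over the good moduli. By the bound for $H_k$ in~\eqref{bet}, the law $F$ is determined by its moments. Corollary~\ref{cdist} follows.
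\end{proof}

\begin{proof}[Proof of Theorem~\ref{tsq}]
By the Erd\H os--Tur\'an inequality and Lemma~\ref{lmom}, it is enough to prove the first bound. We may assume that $|h|\leq Q$ and $\eps\leq\frac1{10}$.

Suppose first that $\lambda\leq X^{2/3}Q^\eps$. Since $T\leq Q/X$, we have
\[
\frac{X^4}{T\lambda}\geq X^{13/3}Q^{-1-\eps}\geq Q^{2\eps},
\]
and Theorem~\ref{tbil} applies.

Now suppose that $\lambda>X^{2/3}Q^\eps$. Take a primitive vector $(u,v)$ with $|(u,v)|_*=1/\lambda$. Then $|u|,|v|\leq X/\lambda$, and $\Delta=mv-nu$ satisfies $|\Delta|\leq3X^2/\lambda$ on $I\times J$. The points with a given $\Delta$ form a progression of step $(u,v)$ with at most $X$ terms. At most one coprime pair has $\Delta=0$. On the other lines we use Lemma~\ref{lline}. Dropping its last term costs
\[
\ll\sum_{m\in I,\ n\in J}\frac{|hv|}n\ll\frac{|h|X^2\log Q}\lambda .
\]
What remains on each line is an incomplete Kloosterman sum modulo $|\Delta|$. By completion and Weil's bound, it is $\ll|h|Q^{o(1)}(|\Delta|^{1/2}+X/|\Delta|)$. Summing over $\Delta$, we obtain the total bound
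\[
|h|Q^{o(1)}\big(X^3\lambda^{-3/2}+X+X^2/\lambda\big)\ll|h|X^2Q^{-\eps}.\qedhere
\]
\end{proof}

\end{document}
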